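\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathcal R}
\newcommand{\BB}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\XX}{\mathcal X}
\newcommand{\td}{\tilde\partial}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Non-integrability of gravity waves]{Non-integrability of periodic gravity waves on deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two-dimensional periodic gravity waves on deep water form a Hamiltonian system which conserves energy and horizontal momentum. We prove that every first integral which is analytic near the state of rest, in a Sobolev space of arbitrarily high order, is a function of these two.
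\end{abstract}

\maketitle

\section{Introduction}

When viscosity and vorticity are neglected, the motion of deep water under gravity is determined by two functions on the free surface. For a two-dimensional flow which is $2\pi$-periodic in the horizontal variable $x$, these are the elevation $\eta$ and the trace $\psi$ of the velocity potential $\phi$. The potential is periodic and harmonic in $\{y<\eta(x)\}$, and its gradient vanishes at great depth. We take the acceleration of gravity equal to one and write $G(\eta)\psi=(\phi_y-\eta_x\phi_x)|_{y=\eta}$. The equations of motion then have the Hamiltonian form \cite{Zak68,CS93}
\begin{equation}\label{ww}
\eta_t=\frac{\delta H}{\delta\psi},\qquad \psi_t=-\frac{\delta H}{\delta\eta},\qquad
H=\frac12\int_0^{2\pi}\big(\psi\,G(\eta)\psi+\eta^2\big)\,\frac{dx}{2\pi}.
\end{equation}
We fix the mean level at zero and ignore additive constants in $\psi$. Two conserved quantities remain, the energy $H$ and the horizontal momentum
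\begin{equation*}
P=\int_0^{2\pi}\eta\,\psi_x\,\frac{dx}{2\pi}.
\end{equation*}
Several models for water waves, such as the Korteweg--de Vries equation, have infinitely many analytic first integrals, and it is an old question whether \eqref{ww} has any besides $H$ and $P$. Dyachenko and Zakharov \cite{DZ94} found that all nontrivial four-wave interactions vanish, and conjectured that the system is integrable. Five-wave interactions do not vanish \cite{CW95,DLZ95}, so the Birkhoff normal form is not a function of the actions alone. This does not exclude further integrals. In fact the periodic problem has infinitely many \emph{formal} first integrals (Example~\ref{exa:formal}), so no finite part of the normal form can exclude them. The conjecture was put forward again in \cite{DDLZ19}, after new constants of motion had been found for special solutions.

Our starting point is the method by which Constantin and Kolev \cite{CK06} decided which Sobolev metrics on the diffeomorphism group of the circle are bi-Hamiltonian. They differentiate the identity expressing the extra structure, evaluate it on complex exponentials, and compare rates of growth as a wave number tends to infinity. One short wave fixes the form of the unknown operator, and a triple of waves then gives the obstruction. We treat the identity $dF\cdot X_H=0$ in the same way. One short wave shows that the flow of a first integral $F$ acts on the particles of the free surface. Triples of waves, which make these particles drift, leave room for a single new integral, and four short waves eliminate it. In this way we prove that every first integral of \eqref{ww} which is analytic near the state of rest in some Sobolev space is a function of $H$ and $P$ (Theorem~\ref{thm:main}). No locality or translation invariance is assumed.

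\section{Preliminaries}

We first fix the notation and collect the known facts about \eqref{ww} that will be used. For $s\ge2$, let $\XX^s$ be the space of pairs $(\eta,\psi)$ of real $H^s$ functions on the circle with mean zero. The operator $G(\eta)$ depends analytically on $\eta$ \cite{CM85,BMV22}. In particular, near the origin, $H$ is analytic on $\XX^s$, and the vector field $X_H$ of \eqref{ww} is analytic from $\XX^{s'}$ to $\XX^s$ for $s'$ large.

\begin{definition}
A \emph{first integral} is a $C^\infty$ function $F$ on a neighbourhood of the origin in some $\XX^s$ such that $dF\cdot X_H=0$ at every smooth point $(\eta,\psi)$ of this neighbourhood.
\end{definition}

For $k\in\mathbb Z\setminus\{0\}$ let $\omega_k=\sqrt{|k|}$, and write the Fourier coefficients as
\begin{equation}\label{z}
\eta_k=\frac{|k|^{1/4}}{\sqrt2}\,(z_k+\bar z_{-k}),\qquad
\psi_k=\frac{|k|^{-1/4}}{i\sqrt2}\,(z_k-\bar z_{-k}).
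\end{equation}
In terms of the \emph{actions} $I_k=z_k\bar z_k$, we have $P=\sum kI_k$, and the quadratic part of $H$ is $H_2=\sum\omega_kI_k$. From now on $z_k$ and $\bar z_k$ are independent variables. We denote by $\RR$ the ring of all formal series in these variables with complex coefficients. It is an integral domain.

\begin{definition}
The \emph{index} of a monomial $u$ is the sequence $\ell$, where $\ell_k$ is the exponent of $z_k$ minus that of $\bar z_k$. The \emph{momentum} and the \emph{frequency} of $u$ are
\[
j(u)=\sum k\,\ell_k,\qquad \omega(u)=\sum\omega_k\,\ell_k .
\]
A series is \emph{resonant} if all its monomials have frequency zero.
\end{definition}

A series of index $\ell$ is a fixed monomial times a series in the actions. A homogeneous series in the actions will be called a polynomial in $I$, and regarded as a function on the space of finitely supported complex sequences $I$. We write $\partial_k=\partial/\partial I_k$.

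A function of $x$ built from $(\eta,\psi)$ in a way which commutes with translations has an expansion $\sum f_u\,u\,e^{ij(u)x}$. We identify it with $\sum f_u\,u\in\RR$. Differentiation in $x$ becomes the derivation $\partial u=ij(u)\,u$.

A series $F$ of momentum zero has a formal Hamiltonian vector field $X_F$, with Lie derivative
\[
L_F=-i\sum_k\Big(\frac{\partial F}{\partial\bar z_k}\frac{\partial}{\partial z_k}-\frac{\partial F}{\partial z_k}\frac{\partial}{\partial\bar z_k}\Big).
\]
By conservation of momentum, each coefficient of $L_Ff$ is a finite linear combination of coefficients of $f$. The same holds for all changes of variables made below, so these operations also act on series with coefficients in any vector space. If $F$ depends only on the actions, then $L_F$ multiplies a monomial of index $\ell$ by $-i\sum\ell_k\partial_kF$.

\begin{definition}
A \emph{formal integral} is a series $F\in\RR$ with $L_HF=0$. A series is \emph{tame} if there is an exponent $s$, independent of $n$, such that the coefficient of any monomial of degree $n$ in the modes $k_1,\dots,k_n$ is at most $C_n|k_1\cdots k_n|^s$ in modulus.
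\end{definition}

The derivatives of a first integral at the origin are bounded multilinear forms on one Sobolev space. Hence its Taylor series is a tame formal integral. Tame formal integrals form an algebra which contains $H$ and $P$.

The next result is due to Dyachenko and Zakharov \cite{DZ94} and to Craig and Worfolk \cite{CW95}; see also \cite{BFP23}. Its content is the formula for $N$. The terms of higher degree are normalized by the usual formal procedure.

\begin{proposition}\label{prop:bnf}
There are formal canonical variables $\zeta_k=z_k+\cdots$ and $\bar\zeta_k=\bar z_k+\cdots$, of momenta $k$ and $-k$, in which $H$ is resonant and equals $H_2+N$ up to terms of degree at least five, where
\[
N=\sum_{k,l}kl\min(|k|,|l|)\,I_kI_l-\frac12\sum_k|k|^3I_k^2 .
\]
\end{proposition}

Here and below, actions, indices and frequencies refer to the variables in use. The term of lowest degree of a series has the same expression in all of them.

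\begin{example}\label{exa:formal}
For a square-free integer $\rho\ge1$, the \emph{class} $\rho$ is the set of modes $\pm\rho b^2$ with $b\ge1$. The numbers $\sqrt\rho$ are linearly independent over $\mathbb Q$. Hence, for each $\rho$, the sum of $\omega_k\zeta_k\bar\zeta_k$ over the class $\rho$ is a formal integral.
\end{example}

We introduce the linear forms
\begin{equation}\label{lambda}
c=2\sum_l l|l|\,I_l,\qquad
\lambda_k=\partial_kN-kc=-|k|^3I_k-2k\sum_{|l|>|k|}l\,(|l|-|k|)\,I_l .
\end{equation}
The map $I\mapsto(\lambda_k)$ is triangular. For each $k_0$, it is an automorphism of the space of sequences supported in $|k|\le k_0$. In particular the $\lambda_k$ are linearly independent.

\begin{lemma}\label{lem:actions}
A series annihilated by $L_N$ depends only on the actions. Every formal integral has momentum zero, and its term of lowest degree is a polynomial in $I$.
\end{lemma}

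\begin{proof}
For the first statement it suffices to show that the forms $\partial_kN$ are linearly independent. Suppose that $\sum\ell_k\partial_kN=0$ with $\ell\neq0$ finitely supported, and put $g(r)=\sum k\ell_k\min(|k|,r)$. The coefficient of $I_l$ gives $2g(|l|)=l|l|\,\ell_l$. If $r$ is the largest $|k|$ with $\ell_k\ne0$, then $g(r)=g(r+1)=0$. Hence $\ell_{\pm r}=0$, a contradiction.

Let $F$ be a formal integral with lowest term $F_n$. In the variables $\zeta$ we have $L_{H_2}F_n=0$ and $L_{H_2}F_{n+2}+L_NF_n=0$. The resonant part of the second equation is $L_NF_n=0$, so $F_n$ depends only on the actions. This applies to each component of $F$ of given momentum, since such a component is again a formal integral. Hence only momentum zero occurs.
\end{proof}

Let $D=-i\partial_x$ and $\mathcal E=\sum_{r\ge0}\eta^r|D|^r/r!$. Applying $G(\eta)$ to the traces of the harmonic functions $e^{ikx+|k|y}$, as in \cite{CS93}, we obtain its Taylor series in the form
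\begin{equation}\label{G}
G(\eta)=D\,\mathcal E\,\sgn(D)\,\mathcal E^{-1}.
\end{equation}

\begin{lemma}\label{lem:H}
For each monomial, its coefficient in $(G(\eta)-|D|)e^{iKx}$ vanishes when $|K|$ is large. A coefficient of $H$ of degree $m\ge3$, in which $h$ modes are of size $K\to\infty$ and the others are fixed, is $O(K^{m-2+h/4})$.
\end{lemma}

\begin{proof}
In the first statement, $\sgn(D)$ acts in \eqref{G} as the constant $\sgn K$. For the second, \eqref{G} and the symmetry of $G(\eta)$ bound the kernel of the term of degree $m$ by $C|k|K^{m-2}$, where $k$ is the wave number of either factor $\psi$. The substitution \eqref{z} contributes $K^{h/4-1}$ if both factors $\psi$ have large wave numbers. Otherwise it contributes at most $K^{h/4}$, and we may take $k$ fixed.
\end{proof}

Finally, let $V=\phi_x$ and $B=\phi_y$ be the components of the velocity at the surface. By the shape derivative formula of Lannes \cite{Lan05}, the linearization of \eqref{ww} is
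\begin{equation}\label{lin}
\begin{aligned}
\delta\eta_t&=-\partial_x(V\delta\eta)+G(\eta)(\delta\psi-B\,\delta\eta),\\
\delta\psi_t&=-V\partial_x\delta\psi+B\,G(\eta)(\delta\psi-B\,\delta\eta)-(1+BV_x)\,\delta\eta .
\end{aligned}
\end{equation}
The series $V$ and $B$ have no constant term, and the coefficient of $z_1$ in $V$ is $1/\sqrt2$.

\section{Particle drift on the free surface}

The abscissa $X$ of a surface particle satisfies $X_t=V(X)$. The time derivative following the particle is therefore the derivation
\[
\DD=L_H+V\partial
\]
of $\RR$. To normalize it, we replace $X$ by $X+\gamma(X)$, where $\gamma\in\RR$ has no constant term. Put
\[
Z_k=\zeta_ke^{ik\gamma},\qquad \bar Z_k=\bar\zeta_ke^{-ik\gamma},\qquad J=1+\partial\gamma,\qquad v=V+\DD\gamma .
\]
Let $\tilde L_F$ and $\td$ be given in the variables $Z$ by the formulas which give $L_F$ and $\partial$ in the variables $\zeta$. Since $L_F\zeta_k$ has momentum $k$, we have, for every $A\in\RR$,
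\begin{equation}\label{change}
L_F+A\partial=\tilde L_F+(A+L_F\gamma+A\,\partial\gamma)\,\td .
\end{equation}
In particular $\partial=J\td$ and $\DD=\tilde L_H+v\td$. Adding to $\gamma$ a term $\gamma_m$ of degree $m$ changes $v$ by $L_{H_2}\gamma_m$ and by terms of higher degree. We can thus choose $\gamma$ so that $v$ is resonant in the variables $Z$, and we do so.

\begin{definition}
A \emph{triad} is a triple $(k,l,m)$ of nonzero integers with
\[
\omega_k+\omega_l=\omega_m,\qquad k>0,\quad m>0,\quad l>-k .
\]
\end{definition}

The monomial $Z_kZ_l\bar Z_m$ of a triad is resonant. Its momentum is not zero, because $m>k+|l|$.

\begin{proposition}\label{prop:drift}
We have $v=c+v_3+\cdots$, where $c$ is given by \eqref{lambda} and $v_3$ is cubic. For every triad, $Z_kZ_l\bar Z_m$ or its conjugate has a nonzero coefficient in $v_3$.
\end{proposition}

\begin{proof}
Label the surface particles $(X,Y)$ by $\xi$, and write $X+iY=\xi+p$ and $X-iY=\xi+q$. Order by order, the potential is a combination of the functions $e^{ikx+|k|y}$. Hence
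\begin{equation}\label{kin}
p_t=\sum_{k>0}g_k(t)\,e^{ik(\xi+q)},\qquad q_t=\sum_{k<0}f_k(t)\,e^{ik(\xi+p)}
\end{equation}
for some $f_k$, $g_k$. The pressure is constant along the surface, so $X_{tt}X_\xi+(Y_{tt}+1)Y_\xi=0$, that is,
\begin{equation}\label{dyn}
p_{tt}+q_{tt}+i(q_\xi-p_\xi)+p_{tt}q_\xi+q_{tt}p_\xi=0 .
\end{equation}
These are identities between Taylor series, and we may evaluate them on complex waves
\[
E_r=\varepsilon_re^{i(k_r\xi-\sigma_rt)},\qquad \sigma_r^2=|k_r|,\qquad \varepsilon_r^2=0 .
\]
Here $\zeta_k$ corresponds to $(k_r,\sigma_r)=(k,\omega_k)$, and $\bar\zeta_k$ to $(-k,-\omega_k)$.

Take two or three such waves with $\sum\sigma_r=0$. In the case of three waves no two are conjugate, so the actions vanish. In both cases the superposition is an exact solution in the variables $\zeta$. Since $X+\gamma(X)$ moves with velocity $v$, both $p$ and $q$ are polynomials in the $E_r$ plus the secular term $v_*t\prod E_r$. The number $v_*$ is the corresponding coefficient of $v$, up to a nonzero factor.

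We use the subscripts $1,13,\dots$ for the coefficients of $E_1,E_1E_3,\dots$, and also for the wave numbers and frequencies of these products. By \eqref{kin} we can scale the $\varepsilon_r$ so that $(p_r,q_r)=(1,0)$ if $k_r>0$ and $(p_r,q_r)=(0,1)$ if $k_r<0$. Then $g_r=-i\sigma_r$ in the first case and $f_r=-i\sigma_r$ in the second.

Consider two waves. If $k_1=k_2$, one of the sums \eqref{kin} has no term in $E_1E_2$, so $v_*=0$. If $k_1=-k_2>0$, the first sum gives $v_*=\sigma_1k_1$. The two waves are then $\zeta_k$ and $\bar\zeta_k$ for some $k$, in either order, with $\sigma_1k_1=k\omega_k$. By \eqref{z} and $Y=(p-q)/2i$ we have $\varepsilon_1\varepsilon_2=2\omega_kI_k$. So the quadratic part of $v$ is $c$, the Stokes drift.

Consider three waves with $k_1,k_2>0>k_3$. By \eqref{kin}, $q_{12}=0$. Since $k_{12}\ne\sigma_{12}^2$, \eqref{dyn} gives $p_{12}=0$, and therefore $g_{12}=0$. For $r=1,2$, the quadratic terms of \eqref{dyn} do not contribute to $E_rE_3$, because $\sigma_r^2k_3+\sigma_3^2k_r=0$. Using $k_{r3}=\sigma_{r3}(\sigma_r-\sigma_3)$ we get $\sigma_3p_{r3}+\sigma_rq_{r3}=0$. If $k_{r3}<0$, the first sum in \eqref{kin} gives $-i\sigma_{r3}p_{r3}=\sigma_r^3$, and so
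\begin{equation}\label{qr3}
q_{r3}=-i\,\sigma_3\sigma_r^2/\sigma_{r3}.
\end{equation}
Now let $(k,l,m)$ be a triad, and put $a=\omega_k$, $b=\omega_l$.

If $l>0$, take $(\sigma_1,\sigma_2,\sigma_3)=(a,b,-a-b)$, which corresponds to $Z_kZ_l\bar Z_m$. Then $k_{13}$, $k_{23}$ and $k_{123}$ are negative. The first sum in \eqref{kin} gives
\[
v_*=a^3q_{23}+b^3q_{13}=-2i\,a^2b^2(a+b)\neq0 .
\]

If $l<0$, then $b<a$. Take $(\sigma_1,\sigma_2,\sigma_3)=(a+b,-b,-a)$, which corresponds to $Z_m\bar Z_l\bar Z_k$. Then $k_{13}$ and $k_{123}$ are positive, and $k_{23}=b^2-a^2<0$. The second sum in \eqref{kin} and \eqref{qr3} give $f_{23}+a^3=-i\sigma_{23}q_{23}=ab^2$, and then
\[
v_*=(ik_3)^2f_3+ik_{23}f_{23}=-i\,ab^2(2a^2-b^2)\neq0 . \qedhere
\]
\end{proof}

Let $\NN=\tilde L_N+c\,\td$, where $N$ and $c$ are written in the variables $Z$. This operator multiplies a monomial of index $\ell$ by $-i\sum\ell_k\lambda_k$. It raises the degree by two, and it is injective on series which have no part of momentum zero. On resonant series, $\DD-\NN$ raises the degree by at least three.

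\begin{lemma}\label{lem:noinv}
Let $\theta$ be an endomorphism of a complex vector space $M$, and let $U$ be a series with coefficients in $M$. If $\DD U=(\partial V)\,\theta U$, then $\theta U=0$.
\end{lemma}

\begin{proof}
From $\partial v=J\,\partial V+\DD J$ we get $\td v=\partial V+\DD\log J$. After replacing $U$ by $\exp(\theta\log J)\,U$, the equation becomes
\[
\DD U=(\td v)\,\theta U .
\]
In the variables $Z$, it holds separately for each component of $U$ of given frequency. Looking at the lowest term of such a component, we see that $U$ is resonant.

Write $U=U^0+U'$, where $U^0$ is the part of momentum zero. The part of nonzero momentum of the equation is
\[
\NN U'+\cdots=(\td v)\,\theta U^0 ,
\]
where the dots are linear in $U'$ and raise its degree by at least three. If $\theta U^0=0$, then $U'=0$ and we are done.

Otherwise let $\tau$ be the lowest term of $\theta U^0$, of degree $d$. Then $U'$ has no term of degree below $d+1$, and
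\[
\NN U'_{d+1}=(\td v_3)\,\tau .
\]
The part of momentum zero of the equation shows that $\tilde L_HU^0$ has no term of degree below $d+4$. Hence $\tilde L_N\tau=0$, and $\tau$ is a polynomial in $I$ by Lemma~\ref{lem:actions}. By Proposition~\ref{prop:drift}, $\tau$ is divisible by $\lambda_k+\lambda_l-\lambda_m$ for every triad. At any finitely supported $I$, this form vanishes for the triad $(k,k,4k)$ when $k$ is large. Thus $\tau=0$, a contradiction.
\end{proof}

\section{First integrals near the state of rest}

Let $F$ be a nonzero tame formal integral without constant term. By Lemma~\ref{lem:actions} it has momentum zero, and its lowest term $F_n$ is a polynomial in $I$ of degree $d=n/2$. We derive a sequence of necessary conditions on $F_n$.

We first need an algebra of operators acting on short waves. Consider sequences $f(K)$ of at most polynomial growth as $K\to+\infty$, modulo rapidly decreasing ones. Put
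\begin{gather*}
\ord f=\inf\{m: f=O(K^m)\},\\
\Delta_jf(K)=f(K+j)-f(K),\qquad \Delta=\Delta_1,\qquad \theta=K\Delta .
\end{gather*}
Let $S^m$ be the space of those $f$ with $\ord\Delta^rf\le m-r$ for all $r\ge0$. It is stable under $\theta$. By summation,
\begin{equation}\label{sum}
\ord\theta f\le m\quad\text{implies}\quad \ord f\le m,\qquad\text{for } m>0 .
\end{equation}
An \emph{operator} is a series $Q=\sum Q_u\,u$ whose coefficients are such sequences. It acts by
\[
Qe^{iKx}=\sum_u Q_u(K)\,u\,e^{i(K+j(u))x},
\]
and this action defines the product. We set $\ord Q=\sup_u\ord Q_u$. The commutator is given by
\begin{equation}\label{comm}
[\Lambda,Q]_u=\sum_{u'u''=u}\Big((\Delta_{j(u'')}\Lambda_{u'})\,Q_{u''}-\Lambda_{u'}\,\Delta_{j(u')}Q_{u''}\Big).
\end{equation}
By Borel's lemma, a formal pseudodifferential operator $\sum_{i\le2m}f_iD^{i/2}$ with $f_i\in\RR$ defines an operator with coefficients in $S^m$, compatibly with products.

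The derivatives $X_H'$ and $X_F'$, applied to variations proportional to $e^{iKx}$, are $2\times2$ matrices of operators. Since $F$ is tame, $X_F'$ has finite order. Differentiating $[X_H,X_F]=0$, we find that $L_H-X_H'$ and $L_F-X_F'$ commute.

We now diagonalize the first of these. By Lemma~\ref{lem:H} we may replace $G(\eta)$ by $D$ in \eqref{lin}. With $\delta\eta=D\chi$, $w=\delta\psi-B\,\delta\eta$ and $\mathfrak a=1+\DD B$, the system becomes
\[
\chi_t=-V\chi_x+w,\qquad w_t=-Vw_x-\mathfrak aD\chi .
\]
It preserves the relation $w=\Lambda\chi$ if
\[
L_H\Lambda+[V\partial_x,\Lambda]+\Lambda^2+\mathfrak aD=0 .
\]
This equation has two formal pseudodifferential solutions $\Lambda_\pm=\mp i\sqrt{\mathfrak a}\,D^{1/2}+\cdots$. Each further coefficient is obtained from the preceding ones on dividing by $\mp2i\sqrt{\mathfrak a}$. The matrix
\[
\Gamma=\begin{pmatrix}D&D\\ BD+\Lambda_+&BD+\Lambda_-\end{pmatrix}
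\]
has a formal pseudodifferential inverse, and
\begin{align*}
\Gamma^{-1}(L_H-X_H')\Gamma&=L_H-\diag(h_+,h_-),\qquad h_\pm=-V\partial_x+\Lambda_\pm,\\
\Gamma^{-1}(L_F-X_F')\Gamma&=L_F-\hat Q .
\end{align*}
The second line defines the matrix $\hat Q$. It has finite order and no term of degree below $n-2$. In degree $n-2$, its first diagonal entry is $-i\,\partial_KF_n$.

The two operators above still commute. Hence an off-diagonal entry $Q$ of $\hat Q$ satisfies $L_HQ=h_\pm Q-Qh_\mp$. A coefficient $Q_u$ of lowest degree is then annihilated by $\omega(u)\mp(\sqrt{K+j(u)}+\sqrt K)$, so $Q=0$. A diagonal entry satisfies
\begin{equation}\label{zc}
L_HQ-L_Fh=[h,Q],\qquad h=-V\partial_x+\Lambda,\quad \Lambda=\Lambda_\pm .
\end{equation}

\begin{proposition}\label{prop:lift}
Each diagonal entry of $\hat Q$ has the form $Q=-iKA+Q'$, where $A\in\RR$, where $Q'$ and $\theta Q'$ have order at most $1/2$, and where
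\begin{equation}\label{lift}
\DD A=(L_F+A\partial)V .
\end{equation}
\end{proposition}

\begin{proof}
We have $\Delta_j=W_j\Delta$, where $W_j$ is a finite linear combination of shifts and $W_1=1$. Put $W=i\sum_uV_u\,u\,W_{j(u)}$, acting on series with sequences as coefficients. By \eqref{comm}, equation \eqref{zc} reads
\begin{equation}\label{E}
K\,W\Delta Q=\DD Q-L_Fh-[\Lambda,Q].
\end{equation}

We claim that $\ord WU=\ord U$ for every $U$. Clearly $\ord WU\le\ord U$. Let $m<\ord U$. Among the monomials $u$ of least degree with $\ord U_u>m$, take one with the largest exponent of $z_1$. The coefficient of $z_1u$ in $WU$ is $iU_u/\sqrt2$ plus terms of order at most $m$. So $\ord WU>m$, which proves the claim.

Let $m=\max(\ord Q,1)$. We show by induction that $\ord\Delta^rQ\le m-r$ for all $r$. Assume this up to $r$, and let $\nu=r+1+\ord\Delta^{r+1}Q$, so that $\nu\le m+1$. Divide \eqref{E} by $K$ and apply $\Delta^r$. The left side has order $\nu-r-1$. On the right, the first two terms have order at most $m-r-1$. By \eqref{comm}, the third has order at most $\max(m,\nu)-r-3/2$. Hence $\nu\le m$, as required.

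Thus $Q$ has coefficients in $S^m$. It follows that $K\Delta_jQ=j\,\theta Q$ modulo $S^{m-1}$, and \eqref{E} becomes
\begin{equation}\label{E2}
\DD Q-(\partial V)\,\theta Q=-iK\,L_FV\quad\text{modulo } S^{m-1/2}.
\end{equation}
Suppose that $m>1$, and let $m'=\max(1,m-1/2)<m$. Lemma~\ref{lem:noinv} with $M=S^m/S^{m'}$ gives $\ord\theta Q\le m'$. Then $\ord Q\le m'$ by \eqref{sum}, a contradiction. So $m=1$.

Since $\theta K=K$, we may now apply Lemma~\ref{lem:noinv} to $(\theta-1)Q$, with $M=S^1/S^{1/2}$. Together with \eqref{sum}, it shows that $(\theta-1)Q$ has order at most $1/2$. Therefore
\[
\Delta(Q/K)=\frac{(\theta-1)Q}{K(K+1)}
\]
has order at most $-3/2$. Hence $Q/K$ has a limit $-iA$, coefficient by coefficient, and $Q'=Q+iKA$ has order at most $1/2$. So has $\theta Q'=Q'+(\theta-1)Q$. The terms of order one in \eqref{E2} give \eqref{lift}.
\end{proof}

We note a consequence for later use. In the coordinates \eqref{z}, the matrix $\Gamma D^{-3/4}$ has a constant term which is bounded with bounded inverse, and its other coefficients are $O(K^{1/2})$. So the coefficients of degree $i$ of this matrix and of its inverse are $O(K^{i/2})$. Those of $\hat Q$ are $O(K)$, and $X_F'=(\Gamma\hat Q+L_F\Gamma)\Gamma^{-1}$. It follows that a coefficient of $F$ of degree $n+\nu$, with two modes of size $K$ and the others fixed, is
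\begin{equation}\label{two}
O(K^{1+\nu}).
\end{equation}

Equation \eqref{lift} says that $L_F+A\partial$ commutes with $\DD$. In other words, the flow of $F$ extends to the surface particles. We now confront this with their drift.

\begin{proposition}\label{prop:grad}
There are polynomials $\alpha,\beta,\mu$ in $I$ such that
\[
dF_n=\alpha\,dP+\beta\,dH_2+\mu\,dN .
\]
Here $\mu$ is homogeneous of degree $d-2$, and $\mu=0$ if $d=1$.
\end{proposition}

\begin{proof}
Let $A$ come from the first diagonal entry of $\hat Q$. It has no term of degree below $n-2$. Its term of degree $n-2$ is $A_0=\lim K^{-1}\partial_KF_n$, a polynomial in $I$. Put $\varphi_k=\partial_kF_n-kA_0$. By Proposition~\ref{prop:lift}, at each point $I$,
\begin{equation}\label{slow}
\ord\Delta\big(\varphi_K/\sqrt K\big)\le-1 .
\end{equation}

Let $\tilde A=A+L_F\gamma+A\,\partial\gamma$. Since $L_F+A\partial$ commutes with $\DD$, equations \eqref{change} and \eqref{lift} give
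\[
\DD\tilde A=\tilde L_Fv+\tilde A\,\td v .
\]
Take the resonant part of nonzero momentum of this equation, and let $A'$ be the corresponding part of $\tilde A$. The terms not involving $A'$ have degree at least $n+1$. As in Lemma~\ref{lem:noinv}, $A'$ has no term of degree below $n-1$, and
\[
\NN A'_{n-1}=(\tilde L_{F_n}+A_0\td)\,v_3 ,
\]
with $F_n$ and $A_0$ written in the variables $Z$. The operator on the right multiplies a monomial of index $\ell$ by $-i\sum\ell_k\varphi_k$. By Proposition~\ref{prop:drift}, for every triad and at every point,
\begin{equation}\label{T}
\lambda_k+\lambda_l=\lambda_m\quad\text{implies}\quad\varphi_k+\varphi_l=\varphi_m .
\end{equation}
We exploit this in three steps.

\emph{Large modes.} Fix a point $I$, supported in $|k|\le k_0$. Then $\lambda_k=0$ for $|k|>k_0$. By \eqref{T}, the function $b\mapsto\varphi_{\rho b^2}$ is additive on the integers with $\rho b^2>k_0$, so it is proportional to $b$ there. The triads with $l<0$ give $\varphi_{-k}=\varphi_k$ for $k>k_0$. Thus $\varphi_k/\omega_k$ depends only on the class of $k$ when $|k|>k_0$.

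Every $K$ lies within $O(\sqrt K)$ of a perfect square. By \eqref{slow}, the values of $\varphi_k/\omega_k$ at $K$ and at this square differ by $o(1)$. So all classes give the same value $\beta(I)$, and $\beta$ is a homogeneous polynomial of degree $d-1$.

The polynomials $R_k=\varphi_k-\omega_k\beta$ also satisfy \eqref{T}, and at each point they vanish for large $|k|$. Taking a triad $(k,l,m)$ with $l$ given and $k$ large, we find that $R_l=0$ wherever $\lambda_l=0$. Hence $R_l/\lambda_l$ is a polynomial.

\emph{Modes of one class.} Let $l,l'$ belong to the class $\rho$. We claim that the polynomial $\Psi=\lambda_{l'}R_l-\lambda_lR_{l'}$, of degree at most $d$, vanishes. We use $\lambda$ as a coordinate. It suffices to consider a point $\lambda$ at which $\lambda_l$ and $\lambda_{l'}$ are positive integers, say at most $i_0$. Choose $b_0$ such that $\lambda$ is supported in $|k|\le\rho b_0^2$, and integers $t_0,\dots,t_d$ with $t_0>2b_0$ and $t_{r+1}>2i_0t_r$. Let $\kappa_r$ be the sequence with value $i$ at the mode $\rho(it_r)^2$ for $1\le i\le i_0$, and value zero elsewhere.

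Consider the point $\lambda+\sum_{r\in S}\kappa_r$, where $S\subset\{0,\dots,d\}$ is not empty, and let $t=t_r$ for some $r\in S$. The triads $(\rho(it)^2,\rho t^2,\rho(i+1)^2t^2)$ give
\[
R_{\rho(it)^2}=i\,R_{\rho t^2},\qquad 1\le i\le i_0 .
\]
Write $l=\pm\rho b^2$ and take $i=\lambda_l$. At our point, the coordinate of the mode $k=\rho(it-b)^2$ is zero, so $R_k=0$. The triad $(k,l,\rho(it)^2)$ then gives $R_l=\lambda_lR_{\rho t^2}$. The same holds for $l'$, so $\Psi$ vanishes at this point. Since $\Psi$ has degree at most $d$,
\[
\sum_{S\subset\{0,\dots,d\}}(-1)^{|S|}\,\Psi\Big(\lambda+\sum_{r\in S}\kappa_r\Big)=0 .
\]
Hence $\Psi(\lambda)=0$. Thus $R_k=\mu_k\lambda_k$, where the polynomial $\mu_k$ depends only on the class of $k$.

\emph{Different classes.} We now have $\partial_kF_n=kA_0+\omega_k\beta+\mu_k\lambda_k$. At a point supported in $|k|\le k_0$, and for $k_0<k<l$, the symmetry of $\partial_k\partial_lF_n$ and \eqref{lambda} give
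\[
k\,\partial_lA_0+\sqrt k\,\partial_l\beta-2kl(l-k)\mu_k=l\,\partial_kA_0+\sqrt l\,\partial_k\beta .
\]
Regard both sides as germs of sequences in $l\to\infty$. Apply a linear functional which vanishes on $l$ and $\sqrt l$ but not on $l^2$. We get $\mu_k=\mu+\mu'/\sqrt k$, with $\mu$ and $\mu'$ independent of $k$. Letting $k\to\infty$ within a class, we see that $\mu_k=\mu$ for every class. The statement follows with $\alpha=A_0-\mu c$.
\end{proof}

The form $N$ is indeed the lowest term of a formal integral, namely $H-\sum\omega_k\zeta_k\bar\zeta_k$. It is excluded by its diagonal part $\sum|k|^3I_k^2$, which is not invariant when the short waves are multiplied by a phase depending on $x$.

\begin{proposition}\label{prop:mu}
We have $\mu=0$.
\end{proposition}

\begin{proof}
Suppose that $\mu\neq0$, so that $n\ge4$. Let $E$ be the space of sequences $I$ supported in $\{2,3,5\}$. On $E$, the Hessian of $N$ has determinant $22\cdot30^2$, so $P$, $H_2$ and $N$ are independent at a generic point of $E$. Near such a point, in any finite number of variables, we have $F_n=\Phi(P,H_2,N)$ and $\mu=\partial\Phi/\partial N$, where $\Phi$ is determined by $F_n|_E$. Hence $\mu|_E\neq0$. Moreover, $\partial_kN=kc$ on $E$ for large $|k|$. So for $|k|,|l|=K+O(1)$ we have on $E$
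\begin{equation}\label{hess}
\partial_k\partial_lF_n=\mu\,\big(2kl\min(|k|,|l|)-|k|^3\delta_{kl}\big)+O(K^2).
\end{equation}
This holds on an open subset of $E$, hence for each coefficient. Fix a monomial $u_0$ in $I_2,I_3,I_5$ whose coefficient $\mu_0$ in $\mu$ is not zero. It has degree $n-4$ in the variables $\zeta$.

Let $\BB$ be the ring of series in $\zeta_1$ and in $\zeta_p,\bar\zeta_p$ for $p=2,3,5$. We restrict series to $\BB$ by setting all other variables $\zeta_k,\bar\zeta_k$ equal to zero, including $\bar\zeta_1$. By the independence of square roots, a monomial of $\BB$ has the frequency and momentum of a single variable only if it is that variable times a monomial in $I_2,I_3,I_5$. Hence $L_H$ acts on $\BB$, and it multiplies a monomial $u$ by $-i\omega(u)+O(I)$.

A \emph{short wave} is a vector $\partial/\partial z_k$ or $\partial/\partial\bar z_{-k}$, where the wave number $k$ is $\pm K$ or $\pm2K$ plus a fixed integer. Its frequency $\sigma$ is $\omega_k$ in the first case and $-\omega_k$ in the second. For short waves $e_1,\dots,e_m$ and a monomial $u$ of $\BB$, let $F_u[e_1,\dots,e_m]$ be the coefficient of $u$ in the restriction of the derivative $F^{(m)}[e_1,\dots,e_m]$. We call $\nu=\deg u+m-n$ its \emph{excess}. The coefficient vanishes if $\nu<0$. Since $F$ is tame, it is $O(K^{ms})$ with $s$ independent of $u$. We shall contradict this bound for $m=4$.

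Differentiating $L_HF=0$ gives
\begin{equation}\label{diff}
L_H\big(F^{(m)}[e_1,\dots,e_m]\big)+\sum_{S\neq\emptyset}F^{(m-|S|+1)}\big[X_H^{(|S|)}[e_S],\,e_{S^c}\big]=0,
\end{equation}
where $S$ runs over the subsets of $\{1,\dots,m\}$. Take the coefficient of $u$. Consider a term in which $X_H^{(|S|)}$ supplies a divisor of $u$ of degree $r$. Its factor $F$ has excess $\nu-r-|S|+1$. By Lemma~\ref{lem:H}, its factor $X_H^{(|S|)}$ is $O(K^{|S|+r-1+h/4})$, where $h=|S|+1$ if the resulting wave is short and $h=|S|$ otherwise.

For $|S|=1$, \eqref{lin} gives more. The part of $X_H'$ with $r=0$ multiplies a short wave by $-i\sigma$. The part with $r=1$ is $-V\partial_x+B|D|\diag(-1,1)+O(1)$, and the matrix $\diag(-1,1)$ reverses the sign of the frequency. The parts with $r\ge2$ are $O(K^{3/2})$. So \eqref{diff} expresses
\[
\big(\omega(u)+\sigma_1+\dots+\sigma_m\big)\,F_u[e_1,\dots,e_m]
\]
through coefficients of the same kind with excess $\nu-r$, $r\ge1$, multiplied by $O(K^r)$, and through the terms with $|S|\ge2$.

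Let $m=3$, with wave numbers $\pm(2K,-K,-K)+O(1)$. Then $|\sigma_1+\sigma_2+\sigma_3|$ is comparable to $\sqrt K$. By \eqref{two}, the terms with $|S|=2$ are $O(K^{7/4+r}K^{\nu-r})$. Those with $|S|=3$ are $O(K^{11/4+r})$ with $r\le\nu-2$. By induction on $\nu$,
\begin{equation}\label{three}
F_u[e_1,e_2,e_3]=O(K^{5/4+\nu}).
\end{equation}

Let $m=4$, with wave numbers $(K,K,-K,-K)+O(1)$. By \eqref{two} and \eqref{three}, the terms with $|S|\ge2$ have the following bounds:
\[
\begin{array}{ll}
|S|=2,\ \text{resulting wave short}: & K^{7/4+r}\,K^{1/4+\nu-r},\\
|S|=2,\ \text{resulting wave fixed}: & K^{3/2+r}\,K^{\nu-r},\\
|S|=3: & K^{3+r}\,K^{\nu-r-1},\\
|S|=4: & K^{4+r},\quad r\le\nu-3 .
\end{array}
\]
All of them are $O(K^{2+\nu})$.

From now on, $u$ is a divisor of $u_0$ times a power of $\zeta_1$. If $\nu=0$, then $F_u$ comes from $F_n$. It vanishes unless $u$ is a monomial in the actions and the four waves form two conjugate pairs, and it is $O(K^3)$ by \eqref{hess}. If $\nu\ge1$, then $\zeta_1$ divides $u$, so $\omega(u)\ne0$. The sum $\sum\sigma_i$ tends to zero if exactly two of the frequencies are positive, and has size $\sqrt K$ otherwise. By induction on $\nu$, the coefficient $F_u[e_1,\dots,e_4]$ is $O(K^{3+\nu})$ in the first case and $O(K^{5/2+\nu})$ in the second.

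Hence only the transport term $-V\partial_x$ contributes at leading order. By induction again, the limits
\[
f_u(j_1,j_2,j_3,j_4)=\lim_{K\to\infty}K^{-3-\nu}F_u\Big[\frac{\partial}{\partial z_{K+j_1}},\frac{\partial}{\partial z_{K+j_2}},\frac{\partial}{\partial\bar z_{K+j_3}},\frac{\partial}{\partial\bar z_{K+j_4}}\Big]
\]
exist, and for $\nu\ge1$ they satisfy
\[
\omega(u)\,f_u=-\sum_{u'}V_{u'}\,T_{j(u')}f_{u/u'} .
\]
Here $u'$ runs over the variables which divide $u$, and
\begin{multline*}
T_jf=f(j_1+j,j_2,j_3,j_4)+f(j_1,j_2+j,j_3,j_4)\\
-f(j_1,j_2,j_3-j,j_4)-f(j_1,j_2,j_3,j_4-j).
\end{multline*}
Among our monomials of excess zero, only $u_0$ is a monomial in the actions. Hence $f_u=0$ unless $u_0$ divides $u$. Therefore
\[
f_{u_0\zeta_1^r}=\frac{(-1/\sqrt2)^r}{r!}\;T_1^rf_{u_0}.
\]
By \eqref{hess},
\[
f_{u_0}=2\mu_0\big(\delta_{j_1j_3}\delta_{j_2j_4}+\delta_{j_1j_4}\delta_{j_2j_3}-\delta_{j_1j_2}\delta_{j_2j_3}\delta_{j_3j_4}\big).
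\]
The first two terms are annihilated by $T_1$. The shifts in $T_1$ raise $j_1$ or $j_2$, or lower $j_3$ or $j_4$. So the only way to make the four entries of $(-r,0,0,0)$ equal in $r$ shifts is to raise $j_1$ each time. Thus $T_1^rf_{u_0}(-r,0,0,0)=-2\mu_0\neq0$.

We have found, for every $r$, a coefficient $F_u[e_1,\dots,e_4]$ which grows like $K^{3+r}$. This contradicts the bound $O(K^{4s})$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $s\ge2$, and let $F$ be a first integral of the water wave equations \eqref{ww} on a neighbourhood of the origin in $\XX^s$. Then the Taylor series of $F$ at the origin is a formal power series in $H$ and $P$. If $F$ is analytic, then $F=\Phi(H,P)$ near the origin, for a convergent power series $\Phi$.
\end{theorem}

\begin{proof}
We may assume that $F(0)=0$. Suppose that the Taylor series is not zero, and let $F_n$ be its lowest term. By Propositions~\ref{prop:grad} and~\ref{prop:mu}, $dF_n$ is a combination of $dH_2$ and $dP$. Since $H_2$ and $P$ are linear in $I$, we have $F_n=\Phi_d(H_2,P)$ for a homogeneous polynomial $\Phi_d$. Then $F-\Phi_d(H,P)$ is a tame formal integral without terms of degree at most $n$. Repeating the argument, we obtain a formal series $\Phi$ such that the Taylor series of $F$ is $\Phi(H,P)$.

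Let $F$ be analytic. On the plane $z_1=\bar z_1=a$, $z_{-1}=\bar z_{-1}=b$ we have
\[
H=a^2+b^2+\cdots,\qquad P=a^2-b^2 .
\]
This is a finite map germ $(\mathbb C^2,0)\to(\mathbb C^2,0)$. By the preparation theorem, $1,a,b,ab$ is a basis of the convergent series in $a,b$ over the convergent series in $H,P$. It is also a basis in the formal setting. Comparing the two expansions of the restriction of $F$, we see that $\Phi$ converges. The analytic functions $F$ and $\Phi(H,P)$ have the same derivatives at the origin on trigonometric polynomials, which are dense in $\XX^s$. Hence they agree near the origin.
\end{proof}

\section{Conclusion}

Energy and momentum are the only independent analytic first integrals of periodic gravity waves on deep water near the state of rest. The integrability conjecture of \cite{DZ94,DDLZ19} therefore fails for the periodic problem in the sense of Poincar\'e: there is not even one additional integral. In particular, any spectral invariant of a Lax pair that is analytic near the origin of a Sobolev space must be a function of $H$ and $P$.

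The earlier results known to us are of two kinds. Benjamin and Olver \cite{BO82,Olv83} found and classified the conservation laws of water waves within a class of local densities; for local conservation laws of the Euler equations without a free surface, see \cite{She26}. Theorem~\ref{thm:main} allows derivatives of any order and arbitrary nonlocal dependence. The second kind concerns resonant interactions. The five-wave amplitudes of \cite{CW95,DLZ95,Lvo97}, and the six-wave amplitudes of \cite{DKZ13}, obstruct an integrable normal form or integrability in the sense of Zakharov and Schulman \cite{ZS88}. The numbers $v_*$ in Proposition~\ref{prop:drift} correspond to five-wave amplitudes in which two of the waves are very short. On the circle such computations leave the formal integrals of Example~\ref{exa:formal} untouched. As far as we know, it had not been proved that the number of independent analytic integrals is finite.

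Besides the method of \cite{CK06}, the proof draws on several classical ideas. The divisibility conditions at resonances go back to Poincar\'e \cite{Poi92}. The linearized commutation relation is the basis of the symmetry approach to integrability \cite{MSS91}. The recognition of a symbol from commutator bounds is in the spirit of Beals \cite{Bea77}. The diagonalization of \eqref{lin} and the straightening of its transport term are standard in the normal form theory of water waves \cite{BFP23}, and \eqref{kin}--\eqref{dyn} is the Lagrangian formulation used by Wu \cite{Wu97}.

The theorem also shows that the normalizing transformation of Proposition~\ref{prop:bnf} loses an unbounded number of derivatives. Suppose it were the Taylor series of a smooth map from a neighbourhood of the origin in some $\XX^s$ to the space with norm $\sqrt{H_2}$. Then $H-\sum\omega_k\zeta_k\bar\zeta_k$ would be a tame formal integral with lowest term $N$, which is impossible.

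Some questions are not covered. The constants of motion of \cite{DDLZ19} are attached to complex singularities of special solutions and are not defined on an open subset of a Sobolev space, so they are compatible with Theorem~\ref{thm:main}. We do not exclude smooth integrals which are flat at the origin. Finally, the proof uses the exact relation $\omega_{a^2}+\omega_{b^2}=\omega_{(a+b)^2}$, and it does not apply as it stands to finite depth or to surface tension.

\end{document}
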